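\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,longtable}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\Th}{\Theta}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\ti}{\widetilde}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
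\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\title[Vanishing threshold for NLKG]{Vanishing of the scattering threshold\\ for the focusing Klein-Gordon equation\\ below the $L^2$ critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the real focusing nonlinear Klein-Gordon equation has non-scattering solutions of every positive energy, in all dimensions $d\ge2$ and for all powers below the $L^2$ critical one. Hence that power is the exact borderline for small energy scattering. The solutions are thin oscillating spherical shells which expand at a sublinear rate. They contain no radiation, no soliton and no breather along any sequence of times. Thus the soliton resolution cannot hold for all solutions, for instance for the quadratic power in three dimensions. The proof has to do without a conserved charge, and with very little regularity of the nonlinearity.
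\end{abstract}

\subjclass[2020]{35L71, 35B40, 35P25, 35C08}
\keywords{nonlinear Klein-Gordon equation, scattering theory, soliton resolution, oscillon, adiabatic invariant}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The problem and overview}
This paper concerns real solutions with finite energy of the nonlinear Klein-Gordon equation (NLKG)
\EQ{\label{NLKG}
 \ddot u-\Delta u+u=f'(u),\qquad u:\R^{1+d}\to\R,\qquad(d\ge2).}
The model is the focusing power
\EQ{\label{power}
 f'(u)=|u|^pu,\qquad 2<p+2<2^\star,}
where $2^\star=2d/(d-2)$ for $d\ge3$ and $2^\star=\I$ for $d=2$. The $L^2$ critical power is $p=4/d$. The conserved energy is
\EQ{
 E(u)=\int_{\R^d}\frac{\dot u^2+|\na u|^2+u^2}{2}-f(u)\,dx,}
and we say that $u$ scatters if it approaches a free solution in the energy norm as $t\to\I$.

For $p>4/d$, Ibrahim-Masmoudi-Nakanishi \cite{IMN} proved that every solution with less energy than the ground state either scatters or blows up, according to the sign of a scaling derivative of the static energy. The case $p=4/d$ was treated in \cite{KSV,CGM}, and Nakanishi-Schlag \cite{NS} described the dynamics slightly above the threshold. These results are the first steps of the soliton resolution conjecture, which predicts that a global solution splits into finitely many solitons and a free wave. See \cite{Nak,Tao} for surveys.

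The ground state energy is positive for every $p>0$, so the variational part of this picture does not see the exponent $4/d$. Our goal is to decide whether the scattering part extends to $p<4/d$, at least for small energy. For complex solutions it does not, because there are small standing waves. For real solutions this obstruction is absent, since no soliton has less energy than the ground state. The real counterparts of the small standing waves are called oscillons. They are expected to radiate and to decay eventually, see \cite{SK} and, for rigorous results on small breathers in one dimension, \cite{GGSZ,KM}.

For $p\le2/d$ the nonlinearity is of long range, and obstructions to scattering go back to Glassey \cite{Gl}. For $2/d<p<4/d$ and $d\le3$, data which are small in suitable weighted Sobolev spaces do scatter, by Hayashi-Naumkin \cite{HN1,HN2} and Sasaki \cite{Sa}. To our knowledge, the question in the energy space has remained open for $2/d<p<4/d$.

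We show that the scattering threshold is zero for every $p<4/d$. The obstruction is a one-dimensional oscillon wrapped around a large sphere. If the radius is $r$ and the thickness is $\la$, then the amplitude is $\la^{-2/p}$ and the energy is of order $r^{d-1}\la^{1-4/p}$. So the energy is conserved if
\EQ{
 \la\sim r^\al,\qquad \al=\frac{(d-1)p}{4-p},}
and the shell becomes relatively thinner in the course of expansion exactly when $p<4/d$. Its tension pulls it inward, and we let it expand with just the escape velocity, which is of order $1/\la$. Then the amplitude tends to zero, so that no soliton remains. The velocity also tends to zero, so that no free wave is produced.

The closest earlier work is on collapsing rings for the $L^2$ supercritical nonlinear Schr\"odinger equation (NLS). They were predicted by Fibich-Gavish-Wang \cite{FGW} and constructed by Merle-Rapha\"el-Szeftel \cite{MRS} and Holmer-Perelman-Roudenko \cite{HPR}. Our leading order law for the parameters is theirs, read in the subcritical range and for increasing radius. We also take from \cite{MRS} the general scheme of a slowly modulated expansion to high order, followed by backward integration and compactness as in \cite{Me,Ma}. Spreading states without radiation appear as a possible asymptotic channel in the theory of Liu-Soffer \cite{LS}. Recently Soffer \cite{So} constructed a solution spreading along a sequence of times, with exactly the critical mass, for an NLS whose nonlinearity is an $L^2$ critical power with a suitable correction.

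All those arguments for NLS use the conservation of mass, and the fact that the nonlinearity preserves a single harmonic in time. Both are lost for \eqref{NLKG}, which causes two difficulties.

The first is that $u$ changes sign twice in each period, while $f'$ has only limited smoothness at $0$. An expansion around the leading term would therefore break down at a finite order. We avoid this by using the phase as an independent variable, as in Whitham's method \cite{Wh}, and normalizing it so that the nodal surfaces are exactly its level sets. The nonlinearity then becomes an analytic map between Banach spaces of periodic functions.

The second and more serious one is the linear stability. The linearized potential has size $\la^{-2}\gg1/t$ and oscillates with all the even harmonics. The energy inequality allows a growth like $\exp(t^c)$, which no finite expansion can compensate. Instead of the missing charge we use the symplectic product of a solution with its own translate by half a period. For periodic Hamiltonian systems in finite dimensions this is a classical invariant, see \cite{CS}. In our problem it is almost conserved, with no use of smoothness in the fast variable. However, it is coercive only at low frequencies, because the higher ones are in parametric resonance with the shell. Those waves cross the shell quickly, and we control them by a Morawetz-type estimate for high derivatives.

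\subsection{Main result}
We first fix the class of nonlinearities and the profile of the shell.

\subsubsection{Nonlinear setting}
We allow any finite sum of energy subcritical powers whose lowest term is focusing. After multiplying $u$ by a constant, this means
\EQ{\label{asm f}
 f'(u)=|u|^pu+\sum_{j=1}^Ja_j|u|^{p_j}u,\qquad f(0)=0,}
where $J\ge0$, $a_j\in\R$, $p,p_j\in(0,2^\star-2)$ and $p_j>p$.

\subsubsection{The profile}
For $0<p<4/d$ we put
\EQ{\label{def al}
 \al=\frac{(d-1)p}{4-p}\in(0,1),\qquad \be=\frac1{1+\al}\in\Bigl(\frac12,1\Bigr),\qquad \ka_*=\sqrt{\frac{4-p}{4+p}}.}
Let $\cc=\frac2\pi\int_0^\pi\sin^{p+2}\te\,d\te$, and let
\EQ{\label{def Q}
 Q(y)=\Bigl[\frac{p+2}{2\cc\cosh^2(py/2)}\Bigr]^{1/p},\qquad -Q''+Q=\cc\,Q^{p+1}\quad\text{on }\R.}
We write $\vec u=(u,\dot u)$ and $\cH=H^1(\R^d)\times L^2(\R^d)$.

\begin{thm}\label{main}
Let $d\ge2$, and assume \eqref{asm f} with $0<p<4/d$. For every $E_*>0$ there are $T>0$, a real radial solution $\vec u\in C([T,\I);\cH)$ of \eqref{NLKG} with $E(u)=E_*$, and smooth functions $r(t),\la(t),\ga(t)$ with the following properties as $t\to\I$.
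\begin{enumerate}
\item $t^{-\be}r(t)$ and $t^{\be-1}\la(t)$ converge to positive limits.
\item With $y=(|x|-r(t))/\la(t)$ and $\te_*=t-\ga(t)-\ka_*y$, we have
\EQ{\label{asymp}
 \bigl\|\vec u(t)-\la^{-2/p}Q(y)(\sin\te_*,\cos\te_*)\bigr\|_{\cH}\to0.}
\end{enumerate}
\end{thm}

For example, if $d=3$ and $f'(u)=|u|u$, the radius, the thickness and the amplitude of the shell are of order $t^{3/5}$, $t^{2/5}$ and $t^{-4/5}$. The first consequence determines the range of powers in which there is a positive scattering threshold.

\begin{cor}\label{cor thr}
Let $d\ge2$ and assume \eqref{asm f}. Then all real solutions with sufficiently small data in $\cH$ scatter if and only if $p\ge4/d$.
\end{cor}

The sufficiency is classical, so our contribution is the necessity. The second consequence excludes even a weak form of the soliton resolution, where the profiles are arbitrary and only one sequence of times is considered.

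\begin{cor}\label{cor SRC}
Let $u$ be as in Theorem \ref{main}. There are no sequence $t_n\to\I$, free solution $v$ with finite energy, finite family $\varphi^j\in\cH$ and points $x_n^j\in\R^d$ such that
\EQ{\label{resol}
 \Bigl\|\vec u(t_n)-\vec v(t_n)-\sum_j\varphi^j(\cdot-x_n^j)\Bigr\|_{\cH}\to0.}
\end{cor}

This applies in particular to $f'(u)=|u|^pu-a|u|^{p_1}u$, with $a>0$ so large that $uf'(u)\le u^2/2$. Then the energy controls the norm in $\cH$ and there is no nonzero static solution in $H^1$. Nevertheless the scattering fails at every positive energy.

Let us point out the limits of the result. Our solutions are special ones, and we claim nothing about their stability, so the conjecture for generic data is not contradicted. The construction needs $d\ge2$, and it says nothing on the soliton resolution for $p\ge4/d$.

\subsection{Some notation and known facts}
We write $\rho=|x|$, $\square=\p_t^2-\Delta$ and $eq(u)=\square u+u-f'(u)$. The inner product in $L^2$ or $L^2\times L^2$ is denoted by $\LR{\cdot,\cdot}$. A quadratic form and its symmetric bilinear form are denoted by the same letter. A table of notation is given in the appendix.

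We use the following facts for $f$ as in \eqref{asm f}.
\begin{enumerate}
\item[(a)] (Cauchy problem \cite{GV1,GV2}.) For data in $\cH$ there is a solution $\vec u\in C(I;\cH)$ with conserved energy, where the length of $I$ depends only on the norm of the data. It is unique among the distributional solutions with $\vec u\in L^\I(I;\cH)$.
\item[(b)] (Small energy scattering \cite{St2}, see also \cite[Section 4]{IMN}.) If $p\ge4/d$, then solutions with small data in $\cH$ scatter. This is used only in Corollary \ref{cor thr}.
\item[(c)] (Radial Sobolev inequality \cite{St1}.) $|\varphi(x)|\lec|x|^{-(d-1)/2}\|\varphi\|_{H^1}$ for radial $\varphi$.
\item[(d)] (Weinstein \cite{W1,W2}.) For $0<p<4$, the operators
\EQ{\label{def L}
 L_+=-\p_y^2+1-(p+1)\cc\,Q^p,\qquad L_-=-\p_y^2+1-\cc\,Q^p}
on $L^2(\R)$ have kernels spanned by $Q'$ and $Q$ respectively. There are $c,C>0$ such that for all $\eta=(\eta_1,\eta_2)\in H^1(\R;\R^2)$
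\EQ{\label{Wein}
 &\LR{L_+\eta_1,\eta_1}+\LR{L_-\eta_2,\eta_2}\\
 &\qquad\ge c\|\eta\|_{H^1}^2-C\bigl[\LR{\eta_1,Q}^2+\LR{\eta_1,Q'}^2+\LR{\eta_2,Q}^2\bigr].}
\end{enumerate}
From now on $0<p<4/d$ and $E_*>0$ are fixed, and we define $\la_*>0$ by
\EQ{\label{def la*}
 2E_*=|S^{d-1}|\,\la_*^{1-4/p}\|Q\|_{L^2(\R)}^2.}

\section{Approximate solution}\label{sect:app}
In this section we construct a shell which solves NLKG up to an arbitrarily high power of $1/t$. Its properties are collected in Proposition \ref{app}, and the rest of the paper uses only those and the asymptotics of the parameters.

\subsection{The ansatz}
Let $r,\la,\ka,\ga$ be functions of $t$, and put
\EQ{\label{def b}
 y=\frac{\rho-r}{\la},\qquad b=\frac\la r,\qquad \e_j=\la^{-k_j}\quad(0\le j\le J),}
where $k_0=2$ and $k_j=2(p_j-p)/p$ for $j\ge1$. We abbreviate $\e=\e_0$. The small parameters are $\bb=(b,\e_0,\dots,\e_J)$. We look for $u=\la^{-2/p}V$ with
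\EQ{\label{ansatz}
 &V=Q(y)\bigl[(1+A)\sin\te+\e h\bigr],\\
 &\te=t-\ga-\Om\ka y-B,\qquad \Om=1-\e\frac{1-\ka^2}2.}
Here $A$ and $B$ depend on $(y,\ka,\bb)$, and $h$ depends on $(\te,y,\ka,\bb)$. The parameters are subject to
\EQ{\label{ODE}
 \la\dot r=\ka,\qquad \la\dot\la=P,\qquad \la^2\dot\ka=K,\qquad \la^2\dot\ga=\Om\ka^2+\frac{1-\ka^2}2,}
where $P$ and $K$ depend on $(\ka,\bb)$.

On functions of $(y,\ka,\bb)$, the derivative $\la^2\p_t$ acts as
\EQ{
 \cT=-(\ka+Py)\p_y+K\p_\ka+(P-\ka b)b\p_b-P\sum_{j=0}^Jk_j\e_j\p_{\e_j}.}
Define
\EQ{\label{def S}
 &\Phi=\Om\ka^2+\frac{1-\ka^2}2+\cT(\Om\ka y+B),\qquad \xi=\Om\ka+\p_yB,\\
 &\cS=\cT-\frac2pP-\Phi\p_\te,\qquad \cD=\p_y-\xi\p_\te.}
Then $\p_t$ and $\la\p_\rho$, applied to $\la^{-2/p}V$, act on $V$ as $\p_\te+\e\cS$ and $\cD$ respectively. Hence $eq(u)=\la^{-2/p}\e Q\cE$, where
\EQ{\label{def cE}
 Q\cE={}&Q(\p_\te^2+1)h+2\cS\p_\te V+\cS(\e\cS V)-\cD^2V-\frac{(d-1)b}{1+by}\cD V\\
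 &-|V|^pV-\sum_{j=1}^Ja_j\e_j|V|^{p_j}V.}

For the dependence on $\te$ we use the Banach spaces
\EQ{\label{def XY}
 \cY&=\{F\in C^1(\R)\mid F(\te+\pi)=-F(\te)\},\\
 \cX&=\Bigl\{h\in\cY\cap C^3(\R)\Bigm| h(0)=0,\ \int_0^\pi h\sin\te\,d\te=0\Bigr\}.}
The operator $\p_\te^2+1$ is an isomorphism from $\cX$ onto the subspace of $\cY$ orthogonal to $\sin\te$ and $\cos\te$ on $(0,\pi)$. Thanks to the condition $h(0)=0$, the map $h\mapsto h/\sin\te$ is bounded from $\cX$ to the algebra of $\pi$-periodic $C^1$ functions. If $A$ and $\|\e h\|_\cX$ are small, then for any $q>0$
\EQ{\label{analytic}
 |V|^qV=Q^{q+1}|\sin\te|^q\sin\te\,\Bigl(1+A+\frac{\e h}{\sin\te}\Bigr)^{q+1},}
and this is an analytic function of $(A,\e h)\in\R\times\cX$ with values in $\cY$.

\subsection{Expansion to all orders}
Let $\cP$ be the class of functions of $(y,\ka)$, with values in $\R$, $\cX$ or $\cY$, which are polynomial in $\ka$ and smooth in $y$, each derivative growing at most polynomially in $y$. It contains $Q^q$ for $q>0$, as well as $Q'/Q=-\tanh(py/2)$. Therefore, if $A,B,h,P,K$ are formal power series in $\bb$ with coefficients in $\cP$, and $A$ has no constant term, then $\cE$ is such a series too.

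\begin{lem}[Formal solution]\label{formal}
There are formal power series $A,B,h,P,K$ in $\bb$ such that $\cE=0$. Their coefficients belong to $\cP$, are $\cX$-valued for $h$, and are independent of $y$ for $P$ and $K$. The series $A$ has no constant term, and $B|_{y=0}=0$. The series $B,P,K$ are divisible by $b$, and their terms of degree one are
\EQ{\label{deg one}
 B_1=\tfrac12\al\ka by^2,\qquad P_1=\al\ka b,\qquad K_1=\al(\ka^2-\ka_*^2)b.}
\end{lem}
\begin{proof}
We first note that if $F\in\cP$ is real and $QF$ is orthogonal to the kernel of $L_\pm$, then $L_\pm(QG)=QF$ has a solution $G\in\cP$. Indeed, there is a solution $QG\in H^2(\R)$ by the Fredholm alternative. For each $k\ge1$ we have $L_\pm(|y|^kQ)\ge|y|^{k-1}Q$ when $|y|$ is large, so the maximum principle bounds $G$ by a polynomial. The derivatives are then bounded by the equation. We make $G$ unique by requiring $G'(0)=0$ for $L_+$ and $G(0)=0$ for $L_-$.

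A subscript $n$ will denote the homogeneous part of degree $n$ in $\bb$. Put $A_0=B_0=P_0=K_0=0$ and
\[ \Sigma(\te)=|\sin\te|^p\sin\te-\cc\sin\te. \]
This function is orthogonal to $\sin\te$ and $\cos\te$. In degree zero we have $V=Q\sin\te$, $\cT=-\ka\p_y$, $\Phi=(1-\ka^2)/2$ and $\xi=\ka$. Hence $2\cS\p_\te V-\cD^2V=(Q-Q'')\sin\te$, and $\cE_0=0$ reduces to $(\p_\te^2+1)h_0=Q^p\Sigma$. This determines $h_0$.

Let $n\ge1$. The unknowns of degree $n$ contribute $-\ka\p_yB_n+(K_n-\ka P_n)y$ to $\Phi_n$, and $\p_yB_n$ to $\xi_n$. Inserting these in \eqref{def cE}, we find
\EQ{\label{deg n}
 Q\cE_n={}&Q(\p_\te^2+1)h_n-(p+1)Q^{p+1}A_n\Sigma\\
 &+\bigl[L_+(QA_n)+2(K_n-\ka P_n)yQ\bigr]\sin\te\\
 &-\bigl[L_-(QB_n)+2P_n(yQ'+\tfrac2pQ)\bigr]\cos\te+QF_n,}
where $F_n$ is determined by the terms of lower degree, and has $\cY$-valued coefficients in $\cP$. We have
\EQ{\label{pairings}
 \LR{yQ'+\tfrac2pQ,Q}=\frac{4-p}{2p}\|Q\|_{L^2}^2\ne0,\qquad \LR{yQ,Q'}=-\frac12\|Q\|_{L^2}^2\ne0.}
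So the $\cos\te$ component of $\cE_n=0$ determines $P_n$ and then $B_n$. The $\sin\te$ component determines $K_n$ and then $A_n$. The remaining component determines $h_n$.

Next we set $b=0$, which is consistent with the recursion because $\cT$ contains $\p_b$ only through $b\p_b$. We claim that then $B=P=K=0$, that $A$ and $h$ are even in $y$, and that $h$ is odd in $\te$. If $b=B=P=K=0$, the choice of $\Om$ gives $\p_\te+\e\cS=\Om\p_\te-\e\ka\p_y$ and $\cD=\p_y-\Om\ka\p_\te$, so that
\EQ{
 (\p_\te+\e\cS)^2-\e\cD^2=(1-\e\ka^2)(\Om^2\p_\te^2-\e\p_y^2).}
Hence, if the claim holds below the degree $n$, then $F_n|_{b=0}$ is even in $y$ and odd in $\te$. It has no $\cos\te$ component, and its $\sin\te$ component times $Q$ is orthogonal to $Q'$. By \eqref{deg n} and the uniqueness, the claim holds in the degree $n$. Thus $B,P,K$ are divisible by $b$.

Finally, the part of $QF_1$ proportional to $b$ is $(d-1)b(\ka Q\cos\te-Q'\sin\te)$. The equation \eqref{def Q} and its first integral give $\|Q'\|_{L^2}^2=\frac p{p+4}\|Q\|_{L^2}^2$. By \eqref{pairings}, the solvability conditions are
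\[ \frac{4-p}pP_1=(d-1)\ka b,\qquad K_1-\ka P_1=-\frac{(d-1)p}{p+4}b. \]
Together with $L_-(y^2Q)=-2Q-4yQ'$, they yield \eqref{deg one}.
\end{proof}

\subsection{Motion of the shell}
We now truncate the five series at a degree $n\ge1$, and use the same letters for the resulting polynomials.

\begin{lem}[Escape orbit]\label{orbit}
The system \eqref{ODE} has a solution for large $t$ such that, as $t\to\I$,
\EQ{\label{param}
 \ka\to\ka_*,\qquad \la r^{-\al}\to\la_*,\qquad \la r/t\to(1+\al)\ka_*.}
\end{lem}
\begin{proof}
Take $\tau=\log r$ as the independent variable, so that $\la^2\dot\tau=\ka b$. Write $\la=\la_*r^\al e^{x_1}$ and $\ka=\ka_*+x_2$. By Lemma \ref{formal},
\[ x_1'=G_1,\qquad x_2'=\al\frac{\ka^2-\ka_*^2}\ka+G_2=2\al x_2-\frac{\al x_2^2}{\ka_*+x_2}+G_2, \]
where $G_1,G_2$ are smooth functions of $(\ka,\bb)$ vanishing at $\bb=0$. Since $0<\al<1$, there is $\de>0$ such that $G_1,G_2$ and their derivatives in $(x_1,x_2)$ are $O(e^{-2\de\tau})$ for small $(x_1,x_2)$. Hence the equations
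\[ x_1=-\int_\tau^\I G_1\,d\tau',\qquad x_2=-\int_\tau^\I e^{2\al(\tau-\tau')}\Bigl[G_2-\frac{\al x_2^2}{\ka_*+x_2}\Bigr]d\tau' \]
can be solved for large $\tau$ by contraction in the set $|x_1|+|x_2|\le e^{-\de\tau}$. We recover $t$ from $dt/dr=\la/\ka$, which gives the last limit, and $\ga$ by integration.
\end{proof}

In particular,
\EQ{\label{sizes}
 r\sim t^\be,\qquad \la\sim t^{1-\be},\qquad \e b=\frac1{\la r}\sim\frac1t,\qquad \ga=o(t),}
and $|\bb|$ is bounded by a negative power of $t$.

\subsection{Localization}
Fix an even function $\chi:\R\to[0,1]$ with $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $(-2,2)$, such that $\chi^q$ is smooth for all $q>0$. The usual cut-off made from $e^{-1/x}$ has this property. Let $\ell=(\log t)^2$, let $\de_0\in(0,1/4)$ be a small constant, and define
\EQ{\label{def U}
 &\phi=\ga+\Om\ka y\,\chi(by/\de_0)+B\,\chi(y/(2\ell)),\qquad \Th(t,x)=t-\phi(t,x),\\
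 &U(t,x,\te)=\la^{-2/p}\chi(y/\ell)V,}
where $\te$ is now an independent variable. For a function $F(t,x,\te)$ we write $F^\Th(t,x)=F(t,x,\Th(t,x))$. The approximate solution is $u_a=U^\Th$. We also need the linearized potential and two tangent vectors,
\EQ{\label{def WZ}
 W=f''(U),\qquad Z_1=\p_\te U,\qquad Z_2=(\p_t-\phi_t\p_\te)U,}
as well as the vector field normal to the level sets of $\Th$ in the Minkowski metric,
\EQ{\label{def D0}
 D_0=g^{-1}(\Th_t\p_t+\na\phi\cdot\na),\qquad g=\Th_t^2-|\na\phi|^2.}
Note that $\p_tu_a=(Z_1+Z_2)^\Th$ and $D_0\Th=1$.

Let $\p$ stand for any of $\la^2\p_t$ and $\la\p_{x_i}$. On functions of $(t,x,\te)$, both $\p$ and $D_0$ act with $\te$ fixed, so that $D_0(F^\Th)=(\p_\te F+D_0F)^\Th$. We call a function $F(t,x)$ \textbf{slow} if
\EQ{\label{def slow}
 |F|\lec1,\qquad |\p^kF|\lec b\quad(k\ge1).}
Put $p_*=\min(p,1)$. We call $F(t,x,\te)$ a \textbf{shell function} if it vanishes for $|y|\ge2\ell$, each $\p^kF$ is continuous, and
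\EQ{\label{def shell}
 |\p^kF|\lec e^{-p_*|y|/2}\quad(k\ge0),\qquad |D_0F|\lec t^{-1}e^{-p_*|y|/2}.}

The accuracy will be measured by an integer $N\ge6$, which determines $n$. The following convention is important for the final step. Only derivatives up to a fixed order, depending on $d$ and $p$, are used. All implicit constants may depend on $d,f,E_*$, but \emph{not on $N$}. The estimates hold for $t\ge T_0$, where $T_0$ and the rate of any $o(1)$ may depend on $N$.

\begin{prop}[Approximate solution]\label{app}
Let $\de_0$ be small, and $n$ be large depending on $N$. Then the following hold for $t\ge T_0$.
\begin{enumerate}
\item $\la^2\phi_t$ and $\la\na\phi$ are slow. The function $\la^2(2\phi_t+|\na\phi|^2)$ is at least $2/3$ everywhere, and equals $1+o(1)$ for $|y|\le3\ell$.
\item $\la^2W$, $\la^{2/p}U$, $\la^{2/p}\p_\te^iZ_1$ and $\la^{2+2/p}\p_\te^iZ_2$ $(i=0,1)$ are shell functions. Up to errors $o(1)e^{-p_*|y|/2}$, we have
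\EQ{\label{leading}
 &\la^2W=(p+1)Q^p|\sin\te|^p,\qquad \la^{2/p}U=Q\sin\te,\\
 &\la^{2/p}Z_1=Q\cos\te,\qquad \la^{2+2/p}Z_2=-\ka_*Q'\sin\te-\tfrac{1-\ka_*^2}2Q\cos\te,}
and the last two relations may be differentiated once in $\te$.
\item $eq(u_a)=R_0^\Th$ and $(\square+1-W^\Th)Z_j^\Th=R_j^\Th$ for $j=1,2$, where $R_0,R_1,R_2$ vanish for $|y|\ge2\ell$ and satisfy $|\p^kR_j|\lec t^{-N-d}$ for $k\ge0$.
\end{enumerate}
\end{prop}
\begin{proof}
For any $C$ we have $|\bb|\ell^C\to0$. So in the region $|y|\le4\ell$, the higher order terms of each polynomial in $\bb$ are negligible compared with the bound for its leading term. This is why the constants do not depend on $N$.

(1) Since $P$ and $K$ are divisible by $b$, we have $\cT\ka=O(b)$ and $\cT\bb=O(b|\bb|)$, and polynomials in $(\ka,\bb)$ are slow. This applies to $\la^2\dot\ga$ and to $\cT(\Om\ka/b)$. The second term of $\phi$ equals $\Om\ka b^{-1}\Psi(\tau)$, where $\Psi(\tau)=\tau\chi(\tau/\de_0)$ and $\tau=by=\rho/r-1$. We have
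\[ \la\p_\rho\tau=b,\qquad \la^2\p_t\tau=-\ka b(1+\tau), \]
and $\la\na(x/\rho)=O(b)$ where $\rho\sim r$. Hence the first derivatives of that term are slow. By \eqref{deg one}, the first derivatives of the third term of $\phi$ are $O(b\ell)$, and its higher derivatives are $O(b)$. Thus $\p\phi$ is slow, and
\begin{align*}
 \la\phi_\rho&=\ka_*\Psi'+o(1),\\
 \la^2\phi_t&=\tfrac12(1+\ka_*^2)-\ka_*^2(1+\tau)\Psi'+O(|\Psi|)+o(1).
\end{align*}
It follows that
\[ \la^2(2\phi_t+|\na\phi|^2)=1+\ka_*^2(1-\Psi')^2+O(|\Psi|+|\tau\Psi'|)+o(1). \]
The third term on the right is $O(\de_0)$, with a constant independent of $\de_0$. For $|y|\le3\ell$ we have $\Psi'=1$ and $\tau=o(1)$. This proves (1).

(2) For $|y|\le2\ell$ the phase $\Th$ agrees with that in \eqref{ansatz}, so $\la^2\phi_t=\Phi$ and $\la\phi_\rho=\xi$. Any term with a derivative on a power of $\chi(y/\ell)$ is supported in $|y|\ge\ell$, and so it is $O(t^{-k}e^{-p_*|y|/2})$ for every $k$. Apart from the cut-off, the functions in question are smooth in $(y,\ka,\bb)$. For $W$ this follows from the factorization as in \eqref{analytic}. They are $O(Q^{p_*})$ together with their derivatives in these variables. Setting $\bb=0$ and $\ka=\ka_*$ gives \eqref{leading}.

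It remains to estimate the derivative $D_0$. By \eqref{sizes}, $D_0\ka$ and $D_0\bb$ are $O(1/t)$. Moreover
\[ \la^2gD_0y=\xi-(1-\e\Phi)(\ka+Py). \]
The right side is a polynomial in $\bb$. At $b=0$ it equals $\Om\ka-\Om\ka=0$, and its term of degree one is $\p_yB_1-P_1y=0$. So it is $o(b)$, and $D_0y=o(1/t)$. This proves (2).

(3) By the chain rule there is a $\cY$-valued smooth function $R_0(t,x,\cdot)$ such that
\EQ{\label{family}
 eq\bigl(U(t,x,\Th+\vartheta)\bigr)=R_0(t,x,\Th+\vartheta)}
for every constant $\vartheta$. It equals $\la^{-2/p}\e Q\cE$ for $|y|\le\ell$, and it is $O(t^{-k})$ for every $k$, with its derivatives, for $\ell\le|y|\le2\ell$. By \eqref{analytic}, $\cE$ is a smooth $\cY$-valued function in a region $|\bb|\LR y^C\ll1$, with derivatives of polynomial growth in $y$. It vanishes to the order $n+1$ at $\bb=0$. Taylor's formula gives $\|\p^kR_0\|_\cY\le C_n|\bb|^{n+1}\ell^{C_n}$, which is as small as we wish by \eqref{sizes}. Differentiating \eqref{family} in $\vartheta$ and in $t$, we obtain the equations for $Z_j^\Th$, with $R_1=\p_\te R_0$ and $R_2=(\p_t-\phi_t\p_\te)R_0$.
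\end{proof}

\section{Linearized flow}\label{sect:lin}
In this section we prove the following bound, which is the main step of the paper.

\begin{prop}[Polynomial growth]\label{linear}
There is $C_0>0$, independent of $N$, such that for $T_0$ large and $T_0\le t_1\le t_2$, every radial finite energy solution of $(\square+1-W^\Th)\psi=0$ satisfies
\EQ{
 \|\vec\psi(t_2)\|_\cH\le t_2^{C_0}\|\vec\psi(t_1)\|_\cH.}
\end{prop}

All functions in this section are radial. The differential inequalities are derived for solutions which are smooth in $x$, and their consequences extend by density.

\subsection{The phase as the time variable}
We change the coordinates from $(t,x)$ to $(s,x)$, where $s=\Th(t,x)$. The Jacobian is $\Th_t=1+O(\e)$, and $s/t\to1$ uniformly in $x$. On each slice $s=\mathrm{const}$ the potential is smooth, since its only singular factors are powers of $|\sin s|$.

From now on $\na$ is taken with $s$ fixed. Put
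\EQ{\label{def D}
 X=g^{-1}(\na\phi)_{t\text{ fixed}},\qquad \mu=(g/\Th_t)^{1/2},\qquad D=D_0+\tfrac12\dv X.}
Then $D_0=\p_s+X\cdot\na$. For radial $\psi$, completing the square shows that the Lagrangian density of $\square$ becomes $[\mu^2(D_0\psi)^2-\mu^{-2}|\na\psi|^2]\,dsdx$. Therefore
\[ \Th_t^{-1}\square\psi=(D_0+\dv X)\mu^2D_0\psi-\na\cdot(\mu^{-2}\na\psi). \]
In terms of $w=\mu\psi$, the equation $(\square+1-W^\Th)\psi=G$ reads
\EQ{\label{new eq}
 D^2w+w+Hw-\ti Ww=\mu g^{-1}G,}
where $\ti W=g^{-1}W^\Th$ and, with $q=\frac12\dv X+\mu^{-1}D_0\mu$,
\EQ{\label{def H}
 &H=-\na\cdot\sa\na+\sv,\qquad \sa=\mu^{-4},\\
 &\sv=g^{-1}-1-D_0q-q^2-\mu^{-1}\na\cdot(\mu^{-2}\na\mu^{-1}).}

In the rest of this section, $r,\la,\e,b,\ell$ denote their values at the point of the slice where $y=0$, so they are functions of $s$. We put $z=(\rho-r)/\la$. Along a slice, $t$ differs from its value at $y=0$ by $O(\min(|y|,1/b))$. Hence this convention changes the parameters by factors $1+O(\e)$, and $z=y(1+O(\e))$. The derivatives $\la^2\p_s$ and $\la\na$ are combinations of the previous $\p$ with slow coefficients. So Proposition \ref{app}(1) implies that
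\EQ{\label{coef}
 \la X,\quad \la^2(\sa-1),\quad \la^2\sv\quad\text{are slow},\qquad \la^2\sv\ge\tfrac12,}
and that $\la^2\sv=1+o(1)$ for $|z|\le2\ell$.

Put $\|w\|_j=\|H^{j/2}w\|_{L^2}$ for integers $j$. After the dilation $x\mapsto\la x$, the operator $\la^2H$ is uniformly elliptic and positive, with coefficients bounded in $C^k$. Every term of $[D,H]$ contains a derivative of one of the slow functions in \eqref{coef}, and so it gains the factor $\e b\sim1/s$. Hence by the elliptic regularity
\EQ{\label{norms}
 &\|w\|_j\sim\|(\e-\Delta)^{j/2}w\|_{L^2},\qquad \|\ti Ww\|_j\lec\e\|w\|_j,\\
 &\|[D,H]w\|_j\lec s^{-1}\|w\|_{j+2}.}

The transport equation $Dw=0$ defines a unitary evolution on $L^2(\R^d)$. We use it to identify the slices with each other, and write $\dot w=Dw$, $\vec w=(w,\dot w)$. With $H_W=H-\ti W$, the homogeneous equation is
\EQ{\label{hom}
 \ddot w+w+H_W(s)w=0.}
It preserves the symplectic form $\si(\vec v,\vec w)=\LR{v,\dot w}-\LR{\dot v,w}$. Since $W$ is $\pi$-periodic in $\te$ and $\la^2W$ is a shell function, the values of $\ti W$ at the times $s$ and $s+\pi$ on an integral curve of $D_0$ differ by $O(\e/s)$. Together with \eqref{norms}, this gives
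\EQ{\label{periodic}
 |\LR{(H_W(s+\pi)-H_W(s))v,w}|\lec s^{-1}\|v\|_1\|w\|_1.}

We use the energies
\EQ{\label{def Ej}
 E_j(\vec w)=\|\dot w\|_j^2+\|w\|_j^2+\|w\|_{j+1}^2\qquad(j\ge0).}
For solutions of \eqref{hom} they satisfy, by \eqref{norms},
\EQ{\label{dEj}
 \frac d{ds}E_j=2\LR{H^j\dot w,\ti Ww}+O(s^{-1})E_j.}
In particular each $E_j$ changes by at most a bounded factor in time $\pi$. We fix an even integer $m$ with $m(1-\be)\ge2$, so that $m>4$ and $\la^{-m}\lec s^{-2}$, and put
\EQ{\label{def *}
 \|\vec w\|_*^2=E_1(\vec w)+E_m(\vec w).}
The spectral theorem gives, for any $\de>0$,
\EQ{\label{interp}
 \e E_0\lec E_1,\qquad E_j\le\|\vec w\|_*^2\quad(1\le j\le m),\qquad E_2\le\de E_1+C_\de E_m.}

\subsection{The half period form}
Let $\Gamma(s)$ be the solution operator of \eqref{hom} from the time $s$ to $s+\pi$. We define a quadratic form on the data at the time $s$ by
\EQ{\label{def F}
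 \cF(\vec w)=\si(\vec w,\Gamma(s)\vec w).}
To describe its bad directions, we introduce the rotating components
\EQ{\label{def eta}
 \eta(\vec w)=(\eta_1,\eta_2)=(w\sin s+\dot w\cos s,\ w\cos s-\dot w\sin s),}
and the functions $Q_0=\la^{-2/p}Q(z)$, $Q_1=\la^{-2/p}Q'(z)$. By \eqref{param}, their norms in $L^2(\R^d)$ have positive limits. Put
\[ \Pi(\vec w)=\LR{\eta_1,Q_0}^2+\LR{\eta_1,Q_1}^2+\LR{\eta_2,Q_0}^2. \]

\begin{lem}[Adiabatic invariant]\label{lem F}
Solutions of \eqref{hom} satisfy $|\frac d{ds}\cF|\lec s^{-1}E_1$. Moreover there are $c,C>0$ such that for all data
\EQ{\label{F coer}
 cE_1-CE_2-C\e\Pi\le\cF\le C(E_1+E_2).}
\end{lem}
\begin{proof}
For a solution we have $\cF=\si(\vec w(s),\vec w(s+\pi))$. Hence
\[ \frac d{ds}\cF=\LR{(H_W(s)-H_W(s+\pi))w(s),w(s+\pi)}, \]
and the first claim follows from \eqref{periodic}.

For \eqref{F coer}, we regard \eqref{hom} as a forced harmonic oscillator. Let
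\[ w^0(\tau)=w(s)\cos\tau+\dot w(s)\sin\tau=\eta_1\sin(s+\tau)+\eta_2\cos(s+\tau). \]
The Duhamel formula gives
\[ \vec w(s+\pi)=-\vec w(s)+\int_0^\pi(-\sin\tau,\cos\tau)\,(H_Ww)(s+\tau)\,d\tau, \]
and so
\EQ{
 \cF=\int_0^\pi\LR{H_W(s+\tau)w^0(\tau),w(s+\tau)}\,d\tau.}
Since $\|H_Wv\|_{L^2}\lec\|v\|_2$, the Duhamel formula also bounds $w(s+\tau)-w^0(\tau)$ in $L^2$ by $CE_2^{1/2}$. Thus we may replace $w(s+\tau)$ by $w^0(\tau)$, with an error $O(E_2)$. With a further error $o(1)E_1$, we may replace $H(s+\tau)$ by $H(s)$, and $\ti W(s+\tau)$ by $(p+1)\e Q(z)^p|\sin(s+\tau)|^p$. Here we used \eqref{norms} and Proposition \ref{app}(2). Now
\[ \frac2\pi\int_0^\pi\sin^p\te\,(\sin^2\te,\ \sin\te\cos\te,\ \cos^2\te)\,d\te=\Bigl(\cc,\ 0,\ \frac{\cc}{p+1}\Bigr). \]
Therefore
\EQ{\label{F main}
 \frac2\pi\cF={}&\LR{(H-(p+1)\cc\e Q(z)^p)\eta_1,\eta_1}+\LR{(H-\cc\e Q(z)^p)\eta_2,\eta_2}\\
 &+O(E_2)+o(1)E_1.}
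This implies the upper bound.

For the lower bound, take a partition $\chi_1^2+\chi_2^2=1$ such that $\chi_1=1$ for $|z|\le\ell$, $\chi_1=0$ for $|z|\ge2\ell$, and $|\p_z\chi_i|\lec1/\ell$. The main part of \eqref{F main} is the sum of its values at $\chi_1\eta$ and $\chi_2\eta$, up to $O(\e\ell^{-2})\|\eta\|_{L^2}^2$. On the support of $\chi_2$ we have $Q^p=o(1)$, so the second value is $\gtrsim\|\chi_2\eta\|_1^2$. On the support of $\chi_1$ we have $\sa=1+o(1)$, $\sv=\e(1+o(1))$ and
\[ \rho^{d-1}d\rho=(\la_*^{1-4/p}+o(1))\la^{4/p}dz. \]
So we can apply \eqref{Wein} to $\la^{2/p}\chi_1\eta$ as a function of $z$. Altogether, the main part of \eqref{F main} is at least $c\|\eta\|_1^2-C\e\Pi$. Since $E_1\le\|\eta\|_1^2+E_2$, we obtain \eqref{F coer}.
\end{proof}

\subsection{High frequencies}
We have to compensate the term $E_2$ in \eqref{F coer} by a multiple of $E_m$. The identity \eqref{dEj} alone gives the growth rate $\e$, which is too large. However, the bad term is localized on the shell, where a Morawetz-type functional provides a dissipation of order $1/\la$.

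\begin{lem}[Corrected higher energy]\label{lem G}
There is a quadratic form $\cM$, depending on $s$, such that $|\cM|\lec E_{m-1}+E_m$, and $\cG=E_m+\la^{-1}\cM$ satisfies
\EQ{
 \frac d{ds}\cG\le Cs^{-1}\|\vec w\|_*^2}
for all solutions of \eqref{hom}.
\end{lem}
\begin{proof}
Let $\omega=\rho^{(d-1)/2}\chi(4(\rho/r-1))$, and define functions of $\rho\in\R$ by
\[ F_j=\p_\rho^j(\omega w),\qquad G_j=\p_\rho^j(\omega\dot w). \]
All integrals in this proof are with respect to $d\rho$, and $X$ is identified with its radial component. For $j=m-1$ and $j=m$, \eqref{hom} implies
\EQ{\label{1D}
 &D_0F_j=G_j+I_j,\\
 &D_0G_j=\sa F_{j+2}-(1+\sv)F_j+\p_\rho^j(\ti WF_0)+I_j',\\
 &\|I_j\|_{H^1(\R)}+\|I'_j\|_{L^2(\R)}\lec r^{-1}\|\vec w\|_*.}
To see the last bound, note that each error term carries one of the following factors: a derivative of $X$ or the relative size of $D_0\omega$, which are $O(1/s)$; a derivative of $\sa$ or $\sv$, which is $O(\e/r)$; or a factor $1/r$ from the spatial derivatives of $\omega$. Each further derivative on these factors yields $O(1/\la)$. At most $j+1$ derivatives fall on $w$, and at most $j$ on $\dot w$. So the bound follows from \eqref{norms}, \eqref{interp} and $r\lec s$.

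Let $\sm=\arctan z$ and $\zeta=(1+z^2)^{-1}$, so that $\p_\rho\sm=\zeta/\la$. We measure the solution on the shell by
\[ Y^2=\int\zeta(F_m^2+F_{m+1}^2+G_m^2),\qquad Y_-^2=\sum_{j<m}\la^{2(j-m)}\int\zeta(F_j^2+G_j^2). \]
Summing the usual interpolation inequality over unit intervals in $z$, we get for any $\de>0$
\EQ{\label{Y-}
 Y_-^2\le\de Y^2+C_\de\e^mE_0\le\de Y^2+C_\de's^{-2}\|\vec w\|_*^2.}
Since $\la^2W$ is a shell function,
\EQ{\label{W bd}
 |\p_\rho^j(\ti WF_0)|\lec\e\zeta\sum_{i\le j}\la^{i-j}|F_i|.}
The operator $H^{m/2}$ is a differential operator, and $\omega=\rho^{(d-1)/2}$ on the support of $\ti W$. So in the same way \eqref{dEj} gives
\EQ{\label{dEm}
 \frac d{ds}E_m\le C\e(Y^2+Y_-^2)+Cs^{-1}E_m\le C_1\e Y^2+Cs^{-1}\|\vec w\|_*^2.}

Next we use \eqref{1D}, the formula $\frac d{ds}\int F=\int(D_0F+F\p_\rho X)$, and integration by parts. Modulo $O(r^{-1}\|\vec w\|_*^2)$ we obtain
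\EQ{\label{Mor1}
 \frac d{ds}\int\sm G_jF_{j+1}={}&-\frac1{2\la}\int\zeta\bigl[\sa F_{j+1}^2+G_j^2-(1+\sv)F_j^2\bigr]\\
 &+\int F_{j+1}\bigl[G_jD_0\sm+\sm\,\p_\rho^j(\ti WF_0)\bigr],}
\EQ{\label{Mor2}
 \frac d{ds}\int\frac\zeta\la G_jF_j={}&\frac1\la\int\zeta\bigl[G_j^2-\sa F_{j+1}^2-(1+\sv)F_j^2\bigr]\\
 &+\int F_j\Bigl[G_jD_0\frac\zeta\la-F_{j+1}\p_\rho\frac{\sa\zeta}\la+\frac\zeta\la\p_\rho^j(\ti WF_0)\Bigr].}
Define
\[ \cM_0=\int\sm(G_mF_{m+1}+G_{m-1}F_m)+\frac\zeta{2\la}G_{m-1}F_{m-1}. \]
In its derivative, the first lines of \eqref{Mor1} and \eqref{Mor2} with $j=m-1$ combine to $-\la^{-1}\int\zeta\sa F_m^2$. Adding the first line of \eqref{Mor1} with $j=m$, we get $-(1+O(\e))Y^2/(2\la)$.

On the support of $\omega$ we have $|z|\lec1/b$, and so $|D_0z|\lec\e$. By this and \eqref{W bd}, the second lines are $O(\e Y(Y+Y_-))$ for $j=m$, and $O(\la^{-1}Y_-(Y+Y_-))$ for $j=m-1$. Using \eqref{Y-} with a small $\de$, we conclude
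\[ \frac d{ds}\cM_0\le-\frac1{4\la}Y^2+Cr^{-1}\|\vec w\|_*^2. \]
Clearly $|\cM_0|\lec E_{m-1}+E_m$. Take $\cM=4C_1\cM_0$. Then the negative term in the derivative of $\la^{-1}\cM$ absorbs $C_1\e Y^2$ in \eqref{dEm}. The other terms are $O(s^{-1}\|\vec w\|_*^2)$, because $\la r\sim s$.
\end{proof}

Now we put $\cQ=\cF+C_2\cG$, with a large constant $C_2$. The above two lemmas and \eqref{interp} yield
\EQ{\label{cQ}
 c\|\vec w\|_*^2-C\e\Pi(\vec w)\le\cQ(\vec w)\le C\|\vec w\|_*^2,\qquad \frac d{ds}\cQ\le Cs^{-1}\|\vec w\|_*^2,}
where the latter is for solutions of \eqref{hom}.

\subsection{Neutral directions}
It remains to deal with $\Pi$. Let $w_j=\mu Z_j^\Th$ for $j=1,2$. These functions correspond to shifting the phase and the slow time of the shell. By Proposition \ref{app}(3) they satisfy
\EQ{\label{eq wj}
 \ddot w_j+w_j+H_Ww_j=\ti R_j,\qquad \|\ti R_j\|_{H^m}\lec s^{-N}\le s^{-6}.}
We normalize them by $\hat w_1=\vec w_1$ and $\hat w_2=\la^2\vec w_2$. Proposition \ref{app}(2) gives
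\EQ{\label{wj size}
 E_i(\hat w_j)\lec\la^{-2i}\qquad(0\le i\le m),}
and, up to $o(1)$ in $L^2\times L^2$,
\EQ{\label{wj eta}
 \eta(\hat w_1)=(0,Q_0),\qquad \eta(\hat w_2)=\bigl(-\ka_*Q_1,-\tfrac{1-\ka_*^2}2Q_0\bigr).}
As $\ka_*\ne0$, the Gram matrix of $\hat w_1,\hat w_2$ in $L^2\times L^2$ is uniformly invertible.

\begin{lem}[Approximate kernel]\label{kernel}
We have $|\si(\vec w_1,\vec w_2)|\lec s^{-5}$, and for all data $\vec v$
\EQ{
 |\cQ(\vec v,\hat w_j)|\lec\la s^{-1}\|\vec v\|_*\qquad(j=1,2).}
\end{lem}
\begin{proof}
By \eqref{eq wj} the derivative of $\si(\vec w_1,\vec w_2)$ is $O(s^{-6})$. By \eqref{wj size} we have $\si(\vec w_1,\vec w_2)=O(\e)\to0$. Integration from $s=\I$ gives the first claim.

The functions $Z_j$ and $\p_\te Z_j$ change sign under $\te\mapsto\te+\pi$. Hence the bound on $D_0$ in \eqref{def shell} implies
\[ \|\vec w_j(s+\pi)+\vec w_j(s)\|_{L^2\times L^2}\lec s^{-1}\la^{-2(j-1)}. \]
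Together with \eqref{eq wj}, this shows that $\vec\de:=\Gamma\hat w_j+\hat w_j$ is $O(1/s)$ in $L^2\times L^2$. Since $\Gamma$ is symplectic,
\[ 2\cF(\vec v,\hat w_j)=\si(\vec v,\Gamma\hat w_j)+\si(\hat w_j,\Gamma\vec v)=\si(\vec\de,\Gamma\vec v-\vec v). \]
The right side is $O(s^{-1}E_0(\vec v)^{1/2})=O(\la s^{-1}\|\vec v\|_*)$. For the other part of $\cQ$, Lemma \ref{lem G} and \eqref{wj size} give $|\cG(\vec v,\hat w_j)|\lec\la^{1-m}\|\vec v\|_*$, which is smaller.
\end{proof}

\begin{lem}[Growth of smooth solutions]\label{smooth}
There is $C>0$, independent of $N$, such that the solutions of \eqref{hom} satisfy, for large $s_0\le s_1$,
\EQ{
 \|\vec w(s_1)\|_{H^{m+1}\times H^m}\le s_1^C\|\vec w(s_0)\|_{H^{m+1}\times H^m}.}
\end{lem}
\begin{proof}
Write \eqref{hom} as $\frac d{ds}\vec w=\cL\vec w$, and decompose
\[ \vec w=\vec v+c_1\vec w_1+c_2\vec w_2,\qquad \LR{\vec v,\vec w_1}=\LR{\vec v,\vec w_2}=0, \]
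where $\vec v=(v_0,v_1)$. The map $\eta$ is an isometry of $L^2\times L^2$. Moreover, by \eqref{wj eta}, $\si(\vec v,\vec w_1)=-\LR{\eta_1(\vec v),Q_0}+o(1)E_0(\vec v)^{1/2}$. So \eqref{wj eta} and the orthogonality imply
\[ \Pi(\vec v)\lec\si(\vec v,\vec w_1)^2+o(1)E_0(\vec v). \]
Put $|c|^2=c_1^2+\e^2c_2^2$. By \eqref{cQ} and \eqref{interp}, we can choose $C_3$ so that
\EQ{\label{def I}
 \cI:=\cQ(\vec v)+C_3\e\,\si(\vec v,\vec w_1)^2+s^{-2}|c|^2\sim\|\vec v\|_*^2+s^{-2}|c|^2.}
Up to fixed powers of $s$, this is equivalent to $\|\vec w\|_{H^{m+1}\times H^m}^2$. Hence it suffices to prove that $\frac d{ds}\cI\le Cs^{-1}\cI$.

The equation for $\vec v$ is
\EQ{\label{eq v}
 \frac d{ds}\vec v=\cL\vec v-\dot c_1\hat w_1-\e\dot c_2\hat w_2-\sum_{j=1,2}c_j(0,\ti R_j).}
Since $|c_j|\lec s\la^2\cI^{1/2}\lec s^2\cI^{1/2}$, the last term is $O(s^{-4}\cI^{1/2})$ in $H^{m+1}\times H^m$. Now we differentiate the orthogonality conditions. The oscillator part of $\cL$ is skew-symmetric on $L^2\times L^2$, so
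\[ \LR{\cL\vec v,\vec w_j}+\LR{\vec v,\cL\vec w_j}=-\LR{v_0,H_W\dot w_j}-\LR{v_1,H_Ww_j}. \]
Using \eqref{wj size} with $i=2$ and inverting the Gram matrix, we obtain
\EQ{\label{cdot}
 |\dot c_1|+\e|\dot c_2|\lec\e E_0(\vec v)^{1/2}+s^{-4}\cI^{1/2}\lec\la^{-1}\cI^{1/2}.}

We estimate the three terms of $\cI$ in turn. The contribution of $\cL\vec v$ to $\frac d{ds}\cQ(\vec v)$, together with the explicit dependence of $\cQ$ on $s$, is the derivative along the solution of \eqref{hom} through $\vec v$. It is bounded above by \eqref{cQ}. For the other terms of \eqref{eq v} we use \eqref{cdot} and Lemma \ref{kernel}. Thus
\[ \frac d{ds}\cQ(\vec v)\le C\bigl(s^{-1}+\la^{-1}\cdot\la s^{-1}+s^{-4}\bigr)\cI\le Cs^{-1}\cI. \]
Next, since \eqref{hom} preserves $\si$, Lemma \ref{kernel} gives
\[ \frac d{ds}\si(\vec v,\vec w_1)=-\dot c_2\,\si(\vec w_2,\vec w_1)+O(s^{-4}\cI^{1/2})=O(s^{-4}\cI^{1/2}). \]
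As $|\dot\e|\lec\e/s$, the derivative of the second term of $\cI$ is $O(s^{-1}\cI)$. Finally, \eqref{cdot} implies
\[ \Bigl|\frac d{ds}(s^{-2}|c|^2)\Bigr|\lec s^{-3}|c|^2+s^{-2}|c|\la^{-1}\cI^{1/2}\lec s^{-1}\cI. \qedhere \]
\end{proof}

\subsection{Return to the energy space}
The high regularity in the last lemma can be removed, because the potential is smooth on the slices and each Duhamel iteration gains one derivative.

\begin{proof}[Proof of Proposition \ref{linear}]
On an interval $[s_0,s_1]$, let $\cR_0$ and $\cR$ be the inverses of $D^2+1+H$ and $D^2+1+H_W$ with zero data at $s_0$. By \eqref{dEj} without the potential, $\cR_0$ maps $L^2_sH^j$ to $L^2_sH^{j+1}$ for $0\le j<m$, with norm at most $s_1^C$. By Lemma \ref{smooth} and the Duhamel formula, $\cR$ maps $L^2_sH^m$ to $L^2_sH^{m+1}$ with norm at most $s_1^C$. Since $\ti W$ is bounded on $H^j$, the identity
\[ \cR=\sum_{i=0}^{m-1}\cR_0(\ti W\cR_0)^i+\cR(\ti W\cR_0)^m \]
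shows that $\cR$ is bounded on $L^2_{s,x}$, with norm at most $s_1^C$ for another $C$ independent of $N$.

Let $\psi^0$ be the free solution with the same data as $\psi$ at $t_1$. For $t_1\le t\le t_2$ we have $\psi=\psi^0+\psi^1$, where $\psi^1$ vanishes for $t\le t_1$ and solves
\[ (\square+1-W^\Th)\psi^1=1_{[t_1,t_2]}(t)W^\Th\psi^0. \]
After enlarging $T_0$, we may pass to \eqref{new eq} and apply the bound on $\cR$ with $s_0=t_1/2$ and $s_1=2t_2$. The space-time $L^2$ norms in the two coordinate systems are equivalent, so
\[ \|\psi\|_{L^2([t_1,t_2]\times\R^d)}\le t_2^C\|\vec\psi(t_1)\|_\cH. \]
The energy inequality for $(\square+1)\psi=W^\Th\psi$ completes the proof.
\end{proof}

\section{Exact solution}
In this section we correct $u_a$ to a solution of NLKG, and then derive the corollaries. We go back to the coordinates $(t,x)$. Since $C_0$ in Proposition \ref{linear} is independent of $N$, we may choose first $M$ and then $N\ge6$ such that
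\EQ{\label{def MN}
 p_*M\ge C_0+3,\qquad N\ge M+C_0+3.}
We abbreviate $R=eq(u_a)$. Proposition \ref{app}(3) gives $\|R(t)\|_{L^2}\lec t^{-N}$.

\subsection{Uniform backward estimate}
For a large integer $k$, let $u_k$ be the solution of \eqref{NLKG} with $\vec u_k(k)=\vec u_a(k)$. It is radial by the uniqueness.

\begin{lem}\label{back}
There is $T\ge T_0$ such that for every $k\ge T$, the solution $u_k$ exists on $[T,k]$ and satisfies there
\EQ{\label{boot}
 \|\vec u_k(t)-\vec u_a(t)\|_\cH\le t^{-M}.}
\end{lem}
\begin{proof}
Let $e=u_k-u_a$, and suppose that \eqref{boot} holds on an interval $[t_*,k]$ with $t_*\ge T$. By continuity and the local existence, it suffices to improve \eqref{boot} by a factor $1/2$ on that interval.

First we estimate $e$ in $L^2$. It solves
\[ (\square+1-W^\Th)e=F:=f'(u_a+e)-f'(u_a)-f''(u_a)e-R. \]
Let $\bar p$ be the largest of $p,p_1,\dots,p_J$. Since $|u_a|\le1$, we have $|F+R|\lec|e|^{1+p_*}+|e|^{1+\bar p}$. For $0<q<2^\star-2$, the Sobolev embedding and its dual give $\||e|^{1+q}\|_{H^{-1}}\lec\|e\|_{H^1}^{1+q}$. Hence by \eqref{def MN}
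\[ \|F(t)\|_{H^{-1}}\lec t^{-M(1+p_*)}+t^{-N}\lec t^{-M-C_0-3}. \]
Fix $t\in[t_*,k]$, and let $\psi$ solve $(\square+1-W^\Th)\psi=0$ with $\vec\psi(t)=(0,e(t))$. The time derivative of $\LR{\dot e,\psi}-\LR{e,\dot\psi}$ is $\LR{F,\psi}$, and $\vec e(k)=0$. So $\|e(t)\|_{L^2}^2=\int_t^k\LR{F,\psi}\,d\tau$, and Proposition \ref{linear} yields
\EQ{\label{L2 bd}
 \|e(t)\|_{L^2}\le\int_t^k\tau^{C_0}\|F(\tau)\|_{H^{-1}}d\tau\lec t^{-M-2}.}

Next we recover the derivatives. We have
\[ eq(e)=G:=f'(u_a+e)-f'(u_a)-f'(e)-R. \]
The function $G$ is supported on the shell $|y|\le2\ell$, where $|e|\le1$ by the radial Sobolev inequality. Therefore $|G|\lec|e|+|R|$. The difference $E(u_k)-E(e)$ is an integral over the shell, and we can differentiate it in $t$ using the equations. Since $E(u_k)$ is constant, this gives $\frac d{dt}E(e)=\LR{G,\dot e}$. As $\vec e$ is small, $E(e)\sim\|\vec e\|_\cH^2$. Thus by \eqref{L2 bd}
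\[ \|\vec e(t)\|_\cH\lec\int_t^k\|G(\tau)\|_{L^2}d\tau\lec t^{-M-1}. \]
This is less than $t^{-M}/2$ if $T$ is large, independently of $k$.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{back}, $\vec u_k$ is bounded in $L^\I([T,T'];\cH)$ for each $T'>T$. Hence a subsequence converges weakly-$*$ in these spaces to some $\vec u$, while $u_k\to u$ strongly in $L^q_{loc}$ in space-time for $2\le q<2^\star$. The limit is a real radial distributional solution of \eqref{NLKG}. By the fact (a) of the introduction, $\vec u\in C([T,\I);\cH)$ and its energy is conserved. The weak lower semicontinuity of the norm gives
\EQ{\label{close}
 \|\vec u(t)-\vec u_a(t)\|_\cH\le t^{-M}\qquad(t\ge T).}

The assertion (1) follows from \eqref{param}. For (2), recall that $\p_tu_a=(Z_1+Z_2)^\Th$, and note that $\Th-\te_*\to0$ locally uniformly in $y$. By \eqref{leading} and the dominated convergence,
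\[ \vec u_a(t)-\la^{-2/p}Q(y)(\sin\te_*,\cos\te_*)\to0\quad\text{in }L^2\times L^2. \]
The gradients of the first components of both terms are $O(1/\la)$ in $L^2$. Together with \eqref{close}, this proves \eqref{asymp}.

In particular $\|\na u(t)\|_{L^2}\to0$, and so $\int f(u)dx\to0$ by the Gagliardo-Nirenberg inequality. Since $\la^{1-4/p}r^{d-1}\to\la_*^{1-4/p}$, we obtain from \eqref{def la*}
\[ E(u)=\lim_{t\to\I}\frac12\la^{-4/p}\int_{\R^d}Q(y)^2dx=E_*. \qedhere \]
\end{proof}

\subsection{Absence of radiation and solitons}
\begin{proof}[Proof of Corollary \ref{cor SRC}]
Let $\vec q(t)=\la^{-2/p}Q(y)(\sin\te_*,\cos\te_*)$. Its squared norm in $L^2\times L^2$ tends to $2E_*$, and its gradient is $O(1/\la)$ in the same space. By Plancherel, for any $\varphi\in L^2\times L^2$ and $\de>0$,
\[ |\LR{\vec q(t),\varphi}|\lec\|\widehat\varphi\|_{L^2(|\xi|\le\de)}+\frac{\|\varphi\|_{L^2\times L^2}}{\de\la(t)}, \]
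where $\widehat\varphi(\xi)$ is the Fourier transform. If $\varphi$ is $\vec v(t_n)$ or a translate of $\varphi^j$, then the first term tends to $0$ as $\de\to0$, uniformly in $n$. So \eqref{resol} would imply $\LR{\vec q(t_n),\vec u(t_n)}\to0$. By \eqref{asymp}, however, the limit is $2E_*>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor thr}]
For $p\ge4/d$ this is the fact (b) of the introduction. For $p<4/d$, the solution in Theorem \ref{main} satisfies $\|\vec u(t)\|_\cH^2\to2E_*$, where $E_*>0$ is arbitrary. So a time translate of it has arbitrarily small data in $\cH$. For small $E_*$ it is global in both time directions, by the energy conservation and the Sobolev inequality. It does not scatter, by Corollary \ref{cor SRC}.
\end{proof}

\appendix
\section{Table of Notation}
{\small
\begin{longtable}{l|l}
\hline \quad{\it Constants and profile} & \\
$p,p_j,a_j$: powers and coefficients in $f$ & \eqref{asm f}\\
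$\al,\be,\ka_*,\la_*$: exponents and limits of parameters & \eqref{def al}, \eqref{def la*}\\
$Q,\cc,L_\pm$: 1D ground state and linearized operators & \eqref{def Q}, \eqref{def L}\\
\hline \quad{\it Approximate solution} & \\
$r,\la,\ka,\ga$: radius, thickness, scaled speed, phase shift & \eqref{ODE}\\
$y,b,\e,\e_j,\bb$: scaled variable and small parameters & \eqref{def b}\\
$V,A,B,h,P,K$: unknowns of the expansion & \eqref{ansatz}, \eqref{ODE}\\
$\cX,\cY$: spaces of antiperiodic functions & \eqref{def XY}\\
$\phi,\Th,U,u_a$: global phase and localized profile & \eqref{def U}\\
$W,Z_1,Z_2$: potential and tangent vectors & \eqref{def WZ}\\
slow functions and shell functions & \eqref{def slow}, \eqref{def shell}\\
\hline \quad{\it Linearized flow} & \\
$D_0,D,X,g,\mu$: normal derivatives and coefficients & \eqref{def D0}, \eqref{def D}\\
$H,\sa,\sv,\ti W$: operator and potential on the slices & \eqref{def H}\\
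$E_j,\|\cdot\|_*$: energies & \eqref{def Ej}, \eqref{def *}\\
$\Gamma,\cF$: half period map and its quadratic form & \eqref{def F}\\
$\eta,\Pi$: rotating components and bad directions & \eqref{def eta}\\
$\cG,\cQ,\cI$: almost monotone functionals & Lemma \ref{lem G}, \eqref{cQ}, \eqref{def I}\\
\hline
\end{longtable}}

\end{document}
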